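\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\F{\mathbb{F}}
\def\XX{\mathcal{X}}\def\JJ{\mathcal{J}}\def\PP{\mathcal{P}}\def\NN{\mathcal{N}}\def\DD{\mathcal{D}}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}

\title{Isolated Points on Twists of $X(p)$ and Congruences between Elliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a non-CM elliptic curve over a number field $K$. The elliptic curves with the same mod $p$ Galois representation as $E$ give isolated points on a twist of $X(p)$, and a conjecture of Frey predicts that for large $p$ they are all isogenous to $E$. We prove that distinct isogeny classes give linearly independent points in almost every Hecke eigenspace of the Mordell--Weil group of the Jacobian. Thus Frey's prediction holds for all large $p$ at which a fixed positive proportion of these eigenspaces have dimension at most $1$.
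\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a curve of genus at least 2 over a number field $K$. Every point of $C(K)$ is \textbf{isolated} in the sense of \cite{BELOV}. On modular curves, isolated points are expected to obey laws that are uniform in the level. Bourdon, Gill, Rouse, and Watson \cite{BGRW} prove such a law for points of odd degree on $X_1(N)$ with rational $j$-invariant. They start from Mazur's isogeny theorem \cite{Maz}, which rests on a rank 0 quotient of a modular Jacobian, and in the three cases they leave open the Jacobian has positive rank. The lack of a rank 0 quotient is also a main obstacle to Serre's uniformity problem \cite{Bou}, and the recent new proof of Merel's theorem \cite{Yap} again constructs one. Here we show that on twists of $X(p)$, rank 1 can do the work of rank 0.

We say elliptic curves $E$ and $E'$ over $K$ are \textbf{$p$-congruent} if $E[p]\cong E'[p]$ as Galois modules. Following a question of Mazur \cite{Maz}, Frey \cite{Fre} conjectured that for fixed $E$ and large $p$, every curve $p$-congruent to $E$ is isogenous to $E$. This is known when the height of $E'$ is small in terms of $p$.

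\begin{thm}[Masser, W\"ustholz \cite{MW}]\label{MWthm}
There is an absolute constant $\gamma$ with the following property. If $E$ and $E'$ are $p$-congruent non-CM elliptic curves over $K$ which are not isogenous over $\overline K$, then $p\ll_K\max\{1,h(j(E)),h(j(E'))\}^{\gamma}$.
\end{thm}

The difficulty lies with curves of large height. All curves $p$-congruent to $E$ give $K$-points on a curve $X_E(p)$ with two components, each a twist of $X(p)$. Let $J_E(p)$ be the product of their Jacobians. Let $\NN_p$ be the set of weight 2 newforms of trivial character and level $p$ or $p^2$, so $\#\NN_p\sim p^2/12$. The Hecke operators split $J_E(p)(K)\otimes\R$ into eigenspaces indexed by $\NN_p$ (see $\S2.1$), and we write $r_f$ for the dimension of the $f$-eigenspace. Our main result is the following.

\begin{thm}\label{MainThm}
Let $E/K$ be a non-CM elliptic curve, let $r\geq1$, and let $\delta>0$. There is a constant $p_0=p_0(E,K,r,\delta)$ with the following property. If $p>p_0$ and at least $r$ isogeny classes over $K$ contain a curve $p$-congruent to $E$, then $r_f\geq r$ for at least $(1-\delta)\#\NN_p$ of the forms $f\in\NN_p$. In particular,
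\[
\operatorname{rank}J_E(p)(K)\geq(1-\delta)\,r\,\#\NN_p.
\]
\end{thm}

\begin{cor}\label{FreyCor}
Let $E,K,r,\delta$ be as above and let $p$ be sufficiently large. If $r_f\leq r$ for at least $\delta\,\#\NN_p$ forms $f$, then the curves $p$-congruent to $E$ lie in at most $r$ isogeny classes. If this holds with $r=1$, then every elliptic curve $p$-congruent to $E$ is isogenous to $E$.
\end{cor}

\begin{rmk}
Theorem \ref{MainThm} is unconditional, but we cannot verify the rank hypothesis of Corollary \ref{FreyCor}. So we do not prove Frey's conjecture, nor do we settle Serre's problem. The Birch and Swinnerton-Dyer conjecture identifies $r_f$ with the order of vanishing of an Artin twist of $L(f,s)$. The case $r=1$ of Theorem \ref{MainThm} shows that $r_f\geq 1$ for almost all $f$. If the ranks are usually as small as this and the root number allow, they are usually 1 or 2. There would then be at most two isogeny classes for all large $p$, and only one whenever a positive proportion of the root numbers are $-1$.
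\end{rmk}

The key step is a gap principle on the curve $\XX=X_E(p)_{\overline\Q}$, which does not depend on $E$. For a non-cuspidal point $x$, put
\[
h(x)=h(j(x)),\qquad w(x)=h(x)+\log p.
\]
Let $x_f$ be the $f$-component of the image of $x$ in the Jacobian, and let $\langle\,,\rangle$ be the N\'eron--Tate pairing.

\begin{thm}\label{GapThm}
For each $\varepsilon>0$ there is a constant $C$ with the following property. Let $p>C$, and let $x,y\in\XX(\overline\Q)$ correspond to non-isogenous, non-CM elliptic curves. If $\max\{w(x),w(y)\}\geq C\log p$, then
\[
\sum_{f\in\NN_p}|\langle x_f,y_f\rangle|\leq\varepsilon\sqrt{w(x)w(y)}.
\]
\end{thm}

This is modeled on the inequalities of Mumford \cite{Mum} and Vojta \cite{Voj}. The general uniform versions of those inequalities \cite{DGH}, \cite{YYZ} lead to bounds for $\#C(K)$ that grow with the genus. Vojta's inequality also requires both heights to be large and to be far apart. Theorem \ref{GapThm} asks only that one height exceed a multiple of $\log p$. The gain comes from the automorphisms of $X(p)$, which are as numerous as its genus. Playing one known point against an unknown one with the help of a group action is the idea of Bombieri's equivariant Thue--Siegel principle \cite{Bom}.

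The second ingredient, in Section 3, is a lower bound for the height of $x_f$ in the spirit of Dem'janenko and Manin \cite{Man}. It applies even to the point given by $E$ itself. Points of this kind, and the twisted Jacobians, have been studied by Wuthrich \cite{Wut} and Studnia \cite{Stu}. We prove Theorem \ref{GapThm} in Section 4, using the geometric Frey--Mazur theorem of Bakker and Tsimerman \cite{BT}, and we prove Theorem \ref{MainThm} in Section 5.

\section{Background and Notation}

Throughout, $p$ is a large prime, and implied constants are absolute unless indicated. A \textbf{non-CM point} is always non-cuspidal.

\subsection{Modular curves}
Fix a 2-dimensional $\F_p$-vector space $V$. Let $\XX/\overline\Q$ be the compactified moduli space of pairs $(A,\phi)$, where $A$ is an elliptic curve and $\phi:A[p]\to V$ is an isomorphism taken up to scalars. Taking $V=E[p]$ gives the model $X_E(p)$ over $K$. The curve $\XX$ has two components, distinguished by the Weil pairing, and each is isomorphic to $X(p)$. The group $\mathrm{PGL}(V)$ acts on $\XX$. Its subgroup $G=\mathrm{PSL}(V)$ preserves each component $X$, with quotient map $j:X\to\mathbb P^1$. We have
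\[
n:=\#G=\frac{p(p^2-1)}2,\qquad g:=g(X)=1+\frac{n(p-6)}{12p}.
\]

For $p\nmid m$, the Hecke correspondence $T_m$ sums over the isogenies of degree $m$. These correspondences are self-adjoint, they commute with each other and with $\mathrm{PGL}(V)$, and on $X_E(p)$ they are defined over $K$. The theory of newforms gives
\[
H^0(\XX_\C,\Omega^1)=\bigoplus_{f\in\NN_p}\pi_f,\qquad \dim\pi_f\in\{p-1,p,p+1\},
\]
where $T_m$ acts on $\pi_f$ by the Fourier coefficient $a_f(m)$. Let $\JJ$ be the product of the two Jacobians, and let $e_f\in\End(\JJ)\otimes\R$ be the projector attached to $f$. It is a real linear combination of the $T_m$.

Write $f'$ for the twist of $f$ by the Legendre symbol mod $p$. We have $f=f'$ only for the CM forms, of which there are $O(p)$. The correspondence $T_m$ swaps the components exactly when $m$ is a non-residue. Thus conjugation by $(1,-1)\in\End(\JJ)$ exchanges $e_f$ and $e_{f'}$. If $f\neq f'$, then $e_f+e_{f'}$ restricts to an idempotent $e^f$ on the Jacobian of each component, whose rank on differentials is $\dim \pi_f$.

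\subsection{Heights}
Let $X$ be a component, with Jacobian $J$. We identify $x\in X(\overline\Q)$ with the class of $x-\frac1nj^*(\infty)$ in $J(\overline\Q)\otimes\R$. This is compatible with $G$, and cusps map to 0 by the Manin--Drinfeld theorem. We put $x_f=e_fx$ and $|x|^2=\langle x,x\rangle$, the canonical height for twice the theta divisor. If $f\ne f'$, then $\S2.1$ gives
\begin{equation}\label{half}
|e^fx|^2=2|x_f|^2.
\end{equation}

We use adelic $\Q$-line bundles as in \cite{YZ}, written additively, over any large enough number field. Heights, intersection numbers, volumes, and sums $\sum_v$ over places are normalized to be independent of that field. Adding a real constant $c$ to a bundle means scaling its archimedean metrics so that heights increase by $c$. Let $F=\frac1nj^*\mathcal O(1)$ with the standard metric. It is nef of degree 1, it has height function $h(x)/n$, and $F^2=0$.

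Let $X_1,X_2$ be components, possibly equal, and let $F_1,F_2$ be the pullbacks of $F$ to $X_1\times X_2$. For $S,T\in\Hom(J_1,J_2)\otimes\R$, let $T^*$ be the adjoint, let $\|T\|$ be the operator norm for the Hodge metric, and put $(T,S)=\frac12\operatorname{tr}(T^*S\mid H_1)$. Then $(T,T)\leq g\|T\|^2$. The canonically metrized theta and Poincar\'e bundles pull back to
\begin{itemize}
\item a nef bundle $\theta_T$ on $X_1$ with degree $(T,T)$ and height function $\frac12|Tx|^2$, and
\item a bundle $\PP_T$ on $X_1\times X_2$, linear in $T$, with height function $\langle Tx,y\rangle$.
\end{itemize}
We write $\theta=\theta_{\mathrm{id}}$, and we note that $\|T\|^2\theta-\theta_T$ is nef. Statements about real $T$ follow from the rational case by continuity. We need the following facts. For (i)--(iii), see \cite[$\S\S5.2$, 6.5]{YZ}; (iii) is due to Zhang, Yuan \cite{Yua}, and Chen.
\begin{enumerate}
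\item (Hodge index theorem of Faltings and Hriljac.) If $M$ is an integrable bundle of degree 0 on $X$ with class $z\in J(\overline\Q)\otimes\R$, then $-M^2\geq|z|^2$.
\item (The same formula in families.) $F_1\cdot\PP_T^2=-2\theta_T\cdot F$ and $F_2\cdot\PP_T^2=-2\theta_{T^*}\cdot F$.
\item (Volumes on a surface.) If $P,Q$ are nef, then $\vol(P)=P^3$ and $\vol(P-Q)\geq P^3-3P^2\cdot Q$. If $\vol(M)>0$, then $\vol(M)$ is the supremum of $P^3$ over nef bundles $P$ on birational models such that $M-P$ is effective.
\item At a finite place, the pullback of a canonically metrized bundle on an abelian variety to an open disc or bidisc has a frame of constant norm. Indeed, by Raynaud's uniformization the image lies in a translate of the formal group, where the canonical metric is a model metric.
\end{enumerate}

\subsection{Correspondences}
We write $[L\cdot M]$ for intersection numbers on the surface $X_1\times X_2$ over $\overline\Q$, and say $L$ is \textbf{geometrically nef} if its class there is nef. We have $[\PP_T\cdot F_i]=0$ and $[\PP_T\cdot\PP_S]=-2(T,S)$. A curve $Z$ of degree $M_i$ over $X_i$ induces a map $S_Z:J_1\to J_2$ with $\|S_Z\|\leq\sqrt{M_1M_2}$, and numerically $Z\equiv M_2F_1+M_1F_2-\PP_{S_Z}$.

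\begin{thm}[Bakker, Tsimerman \cite{BT}]\label{BTthm}
For each $Y$ and each prime $p$ sufficiently large in terms of $Y$, non-isotrivial elliptic curves over a smooth quasi-projective complex curve of gonality at most $Y$ are determined up to isogeny by their $p$-torsion local systems.
\end{thm}

\section{Heights in a Single Eigenspace}

In this section we bound $|x_f|$ from below. In $\S3.1$ we attach an arithmetic divisor to a point. In $\S3.2$ we apply the Hodge index theorem to its $G$-orbit, which reduces the problem to an archimedean integral. That integral is estimated in $\S3.3$.

\subsection{Discs around a point}

\begin{lem}\label{DiscLem}
Let $x\in X(\overline\Q)$ be a non-CM point. At each place $v$ there is an embedded open disc $\{|t_v|<1\}$ centered at $x$, equal to the residue disc for almost all $v$, with the following properties.
\begin{enumerate}
\item On the disc, $\log^+|j|$ is constant if $v$ is finite and varies by $O(1)$ if $v$ is archimedean.
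\item If $v$ is archimedean, the disc extends to an embedded disc $\{|t_v|<2\}$ whose $G$-translates cover each point $O(1)$ times.
\item $\omega(x):=-\sum_v\log|(dj/dt_v)(x)|_v=h(x)/6+\log p+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $v$ is archimedean, represent $x$ (up to $G$) by $\tau_0$ in the standard fundamental domain $\DD$ for $\mathrm{SL}_2(\mathbb Z)$, and put $\tau=\tau_0+t_v/4$.

Suppose $v$ is finite, and let $\mathcal O$ be the ring of integers of $\C_v$. If $|j(x)|_v>1$, we deform the Tate parameter as $q=q_0(1+t)$. Otherwise we take a universal deformation over $\mathcal O[[t]]$ of a model with good reduction. In both cases the level structure extends over the disc $|t|<|p|_v^{p/(p-1)}$. In the first case, this holds because $(1+t)^{1/p}$ converges there. In the second, extend a $p$-torsion point to any section $s$. Then $ps$ lies in the formal group, with parameter divisible by $t$. On our disc $ps=ps'$ for a section $s'$ of the formal group vanishing at $t=0$; if $v\mid p$, one uses the logarithm and exponential. So $s-s'$ is the required $p$-torsion section. We rescale $t$ to obtain $t_v$.

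The map from the disc to $X$ is injective. This is clear for Tate curves and for residue discs at $v\nmid p$. In the remaining case, two points with the same image differ by an automorphism of the special fiber which preserves the disc and acts on the $p$-torsion sections by a scalar. Its order is prime to $p$, so it has a fixed point in the disc. There it lifts to characteristic 0, and so it is $\pm1$.

Parts (i) and (ii) are now clear. For (iii), recall that $(q\,dj/dq)^6=j^4(j-1728)^3\Delta$ and that the Kodaira--Spencer map is an isomorphism over $\mathbb Z$. Hence for finite $v$,
\[
|dj/dt|_v^6=\frac{|j^4(j-1728)^3|_v}{\max\{1,|j|_v\}}\quad\text{at }x.
\]
The same holds up to a bounded factor for archimedean $v$. Now apply the product formula. The rescaling contributes $\frac p{p-1}\log p$.
\end{proof}

Let $\hat x$ be the divisor $x$ with Green's function $-\log|t_v|_v$ on each disc and 0 elsewhere. These functions are nonnegative, and their curvatures are probability measures on the boundaries of the discs. With Lemma \ref{DiscLem}(i), this gives
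\begin{equation}\label{hat}
\hat x^2=-\omega(x),\qquad \hat x\cdot\hat y\geq0\ \text{ for }x\neq y,\qquad \hat x\cdot F=\frac{h(x)+O(1)}n.
\end{equation}

\subsection{The Hodge index theorem on an orbit}

\begin{prop}\label{FlatProp}
Let $e\in\End(J)\otimes\R$ be a nonzero self-adjoint idempotent commuting with $G$. Put $s=(e,e)$ and $u(e)=\frac ns\,\theta_e\cdot F\geq0$. For every non-CM point $x\in X(\overline\Q)$,
\[
\Big|\frac n{2s}|ex|^2-h(x)-u(e)\Big|\leq\sqrt{2u(e)\big(\log p+3h(x)+O(1)\big)}+O(1).
\]
\end{prop}

\begin{proof}
The bundles $A=\theta_e-sF$ and $B=\sum_{\gamma\in G}\gamma\hat x-nF$ have degree 0. Since $\theta_e^2\geq0$, we have $-A^2\leq2s^2u(e)/n$. By \eqref{hat} and Lemma \ref{DiscLem}(iii),
\[
-B^2\leq n\big(\omega(x)+2h(x)+O(1)\big)\leq n\big(\log p+3h(x)+O(1)\big).
\]

We claim $\theta_e\cdot\gamma\hat x=\frac12|ex|^2+O(s/n)$. The difference of the two sides is a sum of integrals of Green's functions against the curvature of $\theta_e$. At finite places these vanish by $\S2.2$(iv). At an archimedean place, the curvature is $\mu_e=\frac i2\sum_k\eta_k\wedge\overline\eta_k$, where the $\eta_k$ form an orthonormal basis of the differentials fixed by $e$. This measure is $G$-invariant of mass $s$, so it gives $\{|t_v|<2\}$ mass $O(s/n)$. Its density is subharmonic, hence $O(s/n)$ on $|t_v|\leq1$. This proves the claim.

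It follows that $A\cdot B=\frac n2|ex|^2-s\,u(e)-s\,h(x)+O(s)$. By the Hodge index theorem, $(A\cdot B)^2\leq A^2B^2$, which gives the result.
\end{proof}

\subsection{Mass near the cusps}
For points of bounded height, Proposition \ref{FlatProp} gives a positive lower bound only when $u(e)$ exceeds $2\log p$. So the constant in the next lemma matters.

\begin{lem}\label{MassLem}
We have $\theta\cdot F\ll\log p$. Moreover, $u(e^f)\geq3\log p$ for all but $o(p^2)$ forms $f\in\NN_p$.
\end{lem}

\begin{proof}
The bundle $nF$ is the cuspidal divisor $j^*(\infty)$ with Green's functions $\log^+|j|_v$. Cusps have canonical height 0, and at a finite place the locus $|j|_v>1$ is a union of open discs. By $\S2.2$(iv), for $e=\mathrm{id}$ or $e=e^f$ we get
\[
\theta_e\cdot F=\int_\DD\log^+|j|\,d\mu_e,\qquad\text{while}\qquad\mu_e(\DD)=s/n.
\]
On $\DD$ we have $\log^+|j|=2\pi y+O(1)$, where $y=\operatorname{Im}\tau$. Write $\eta_k=\sum_m a_m(\eta_k)e^{2\pi im\tau/p}d\tau$. The average of the density of $\mu_e$ at height $y$ is
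\[
\varphi_e(y)=\sum_{m\geq1}\beta_e(m)e^{-4\pi my/p},\qquad\beta_e(m)=\sum_k|a_m(\eta_k)|^2.
\]
The strip $0\leq\operatorname{Re}\tau<p$, $y>1/p$ embeds in $X(\C)$, so Parseval's identity gives
\begin{equation}\label{beta}
\beta_{\mathrm{id}}(m)\leq4\pi mp^{-2}e^{4\pi m/p^2}.
\end{equation}
Hence $\varphi_{\mathrm{id}}(y)\ll y^{-2}e^{-y/p}$ for $y\geq1/2$, which proves the first claim.

Now take $e=e^f$. By \eqref{beta}, the terms with $p\mid m$ contribute $O(1/p)$ to $\int_{\sqrt3/2}^\infty\varphi_{\mathrm{id}}\,dy$. So for all but $o(p^2)$ forms $f$, they contribute $o(p^{-2})=o(s/n)$ to $\int_{\sqrt3/2}^\infty\varphi_e\,dy$. For $p\nmid m$ we have $a_m=a_1\circ T'_m$, where the classical Hecke operator $T'_m$ on $\Gamma(p)$ is $T_m$ followed by an element of $\mathrm{PGL}(V)$. On the span of the $\eta_k$ it is $|a_f(m)|$ times a unitary operator. Thus $\beta_e(m)=a_f(m)^2\beta_e(1)$.

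Omitting Euler factors at $p$, we have $\sum_{p\nmid m}a_f(m)^2m^{-1-z}=\zeta(z)L(z,\operatorname{Sym}^2f)/\zeta(2z)$. For non-CM $f$, the symmetric squares are cuspidal and tempered, with the same archimedean component and conductor $p^{O(1)}$. Each arises from just two forms in $\NN_p$. The density theorem of Kowalski and Michel \cite[Thm.~2]{KM} bounds the total number of their zeros with $\operatorname{Re}z\geq\sigma\geq3/4$ and $|\operatorname{Im}z|\leq U$ by $O(U^{O(1)}p^{O(1-\sigma)})$. So there is an absolute $\eta>0$ such that all but $O(p)$ of these $L$-functions have no zero with $\operatorname{Re}z\geq1-2\eta$ and $|\operatorname{Im}z|\leq\log^3p$. For those, the Borel--Carath\'eodory and three circles theorems give $|L(z,\operatorname{Sym}^2f)|=p^{o(1)}$ when $\operatorname{Re}z\geq1-\eta$ and $|\operatorname{Im}z|\leq\log^2p$. Shifting a contour gives
\[
\sum_{p\nmid m}a_f(m)^2e^{-m/\xi}=(1+o(1))\,c_f\,\xi^2\quad\text{for }p^{1/4}\leq\xi\leq p,\qquad c_f=p^{o(1)}.
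\]

Thus the part of $\varphi_e$ with $p\nmid m$ equals $(1+o(1))\alpha y^{-2}$ on $[\sqrt3/2,p^{2/3}]$ for some $\alpha=\alpha_f$. Its integral over $y>p^{2/3}$ is $o(\alpha)$ by Deligne's bound. Since $\DD$ lies between the strips $y\geq1$ and $y\geq\sqrt3/2$ of width 1, we get
\[
\frac sn\leq\Big(\frac2{\sqrt3}+o(1)\Big)\alpha,\qquad\theta_e\cdot F\geq\Big(\frac{4\pi}3+o(1)\Big)\alpha\log p.
\]
So $u(e)\geq(2\pi/\sqrt3+o(1))\log p$, and $2\pi/\sqrt3>3$.
\end{proof}

We also obtain a uniform version of Mumford's inequality.

\begin{cor}\label{MumfordCor}
Let $x\neq y$ be non-CM points of $X(\overline\Q)$, and put $W=w(x)+w(y)$. Then
\[
\langle x,y\rangle\leq O\big(W/p+\sqrt{W\log p}\big).
\]
\end{cor}

\begin{proof}
By the Hodge index theorem and \eqref{hat},
\[
|x+y|^2\leq-(\hat x+\hat y-2F)^2\leq\tfrac16(h(x)+h(y))+O(\log p+W/n).
\]
We have $u(\mathrm{id})\ll\log p$ and $2g/n=\frac16+O(1/p)$. So Proposition \ref{FlatProp} gives $|x|^2\geq\frac16h(x)-O(W/p+\sqrt{W\log p})$, and likewise for $y$. Now subtract.
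\end{proof}

\section{The Gap Principle}

In this section we prove Theorem \ref{GapThm}. After two lemmas in $\S4.1$, we show in $\S4.2$ that a geometrically nef bundle on $X_1\times X_2$ cannot have very negative height on a whole $G$-orbit. In $\S4.3$ we reduce to the nef case by subtracting Hecke correspondences. Throughout, $G$ acts diagonally on $X_1\times X_2$.

\subsection{Preliminary lemmas}

\begin{lem}\label{CurveLem}
Let $Z\subset X_1\times X_2$ be a reduced curve containing no fiber, of degree $M_i$ over $X_i$. If $(T,T)\leq B^2g$, then
\[
|[\PP_T\cdot Z]|\leq2B\Big(\sqrt{gM_1M_2}+g\sqrt{\min\{M_1,M_2\}}\Big).
\]
In particular, $2Bg(F_1+F_2)\pm\PP_T$ is geometrically nef.
\end{lem}

\begin{proof}
Adjunction and the Riemann--Hurwitz formula give
\[
[Z\cdot Z]+(2g-2)(M_1+M_2)\geq(2g-2)\max\{M_1,M_2\}.
\]
Since $[Z\cdot Z]=2M_1M_2-2(S_Z,S_Z)$, we get $(S_Z,S_Z)\leq M_1M_2+g\min\{M_1,M_2\}$. Now apply the Cauchy--Schwarz inequality to $[\PP_T\cdot Z]=2(T,S_Z)$.
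\end{proof}

Our bundles do not have semipositive metrics, so we need a substitute for the arithmetic Hilbert--Samuel formula.

\begin{lem}\label{VolLem}
Let $L$ be an integrable bundle on $X_1\times X_2$ whose underlying class is ample. Let $Q$ be the pullback of $\theta$ from $X_1$, and suppose $L+s_0Q$ is nef for some rational $s_0>0$. Then $\vol(L+c)\geq(L+c)^3$ for all large $c$.
\end{lem}

\begin{proof}
Put $M_s=L+c+sQ$ for $0\leq s\leq s_0$. Take $c\geq s_0\theta^2/g$ so large that $M_s^3\geq1$ for all such $s$. Suppose that on a birational model $M_s=P+N$ with $P$ nef and $N$ effective. Let $d\geq0$ be the degree of $N$ on the generic fiber over $X_1$. By the projection formula,
\[
N\cdot M_s\cdot Q=N\cdot(L+s_0Q)\cdot Q+cgd-(s_0-s)\theta^2d\geq0.
\]
Also $N\cdot P\cdot Q\geq0$. Adding these gives $P^2\cdot Q\leq M_s^2\cdot Q$. So if $\vol(M_s)>0$, then $\S2.2$(iii) shows
\[
\vol(M_{s-\epsilon})\geq\vol(M_s)-3\epsilon M_s^2\cdot Q.
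\]
On the other hand, $M_{s-\epsilon}^3=M_s^3-3\epsilon M_s^2\cdot Q+O(\epsilon^2)$, with a constant independent of $s$ and $\epsilon$. Start from $\vol(M_{s_0})=M_{s_0}^3$ and descend in steps of size $\epsilon=s_0/k$. The volume stays positive, and we reach $\vol(M_0)\geq M_0^3-O(\epsilon)$. Let $k\to\infty$.
\end{proof}

\subsection{An interpolation determinant}

\begin{prop}\label{DetProp}
Let $T\in\Hom(J_1,J_2)\otimes\Q$ commute with $G$, and suppose $\|T\|\leq B$ for an integer $B\geq1$. Let $a,b,t_1,t_2$ be positive rational numbers such that $aF_1+bF_2-\PP_T$ is geometrically nef, $t_1\leq a$, and $nt_2\leq b$. Then for non-CM points $x\in X_1(\overline\Q)$ and $y\in X_2(\overline\Q)$,
\[
\langle Tx,y\rangle\leq O\Big(\big(\tfrac an+t_1\big)w(x)+\big(\tfrac bn+t_2\big)w(y)\Big)+O_B\Big(1+\frac{(a+b+n)\log p}{nt_1t_2}\Big).
\]
\end{prop}

\begin{proof}
Put $L_0=3aF_1+3bF_2-\PP_T$. For a small rational $\beta>0$, let $L$ be $L_0$ plus $\beta$ times the pullback of $\theta$ from $X_2$. The bundle with height function $|Tx-\beta y|^2/2\beta$ is nef, so Lemma \ref{VolLem} applies with $s_0=B^2/\beta$. Let $m$ be large and divisible, and let $\rho=\dim H^0(mL)\sim m^2[L\cdot L]/2$.

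We first find small sections. The section ring of $L$ is finitely generated. So for $c$ large, $H^0(m(L+c))$ is spanned by sections of norm at most 1 at every place. A lattice with successive minima $\lambda_i\leq1$ has at most $\prod_i(2i/\lambda_i+1)$ points in its unit ball. Choosing vectors that realize successive minima, we obtain a basis $s_1,\dots,s_\rho$ with
\begin{equation}\label{small}
-\sum_i\sum_v\log\|s_i\|_{v,\sup}\geq\frac{m^3}6\vol(L+c)+o(m^3)\geq\frac{m^3}6L^3+cm\rho+o(m^3).
\end{equation}

Next we choose $\rho$ independent linear functionals. At each of the $n$ points $(\gamma x,\gamma y)$, fix a local frame and take the Taylor coefficients of orders $(i,k)$ with $i<mt_1$ and $k<mt_2$, in the coordinates $j_1-j(x)$ and $j_2-j(y)$. We claim these $nm^2t_1t_2$ functionals are independent. The divisor $D=\sum_\gamma X_1\times\{\gamma y\}$ has class $nF_2$, so $L-t_2D$ is ample. By Serre vanishing, $H^0(mL)$ surjects onto the sections over $mt_2D$. On each component of $D$ only one point is involved, and $mL$ has degree $3am>mt_1+2g$ there. This proves the claim.

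Let $\Sigma$ be the set of pairs $(x',y')$ such that $j(x')$ and $j(y')$ are roots of unity and $\langle Tx',y'\rangle\geq0$. Since $\sum_\gamma\gamma x'=0$ in $J_1(\overline\Q)\otimes\R$, the set $\Sigma$ contains a point above every pair of roots of unity. It is therefore Zariski dense, and we can complete our functionals to a basis using evaluations at points of $\Sigma$. On $\Sigma$ the $L$-height is at most $O_p(\beta)$.

We now estimate the nonzero determinant formed by applying these functionals to the $s_i$. At a place $v$, work on the products of the discs of Lemma \ref{DiscLem}. Changing the frame by a unit with value 1 at the center acts unipotently on Taylor coefficients, so it does not change the determinant. Changing to the coordinates $t_v$ acts triangularly. Summed over $v$, it costs $i\,\omega(x)+k\,\omega(y)$ for a coefficient of order $(i,k)$.

If $v$ is finite, $mL$ has a frame of constant norm on the bidisc, by Lemma \ref{DiscLem}(i) and $\S2.2$(iv). If $v$ is archimedean, a differential $\eta$ of norm 1 has $\eta/dt_v=O(1)$ on $|t_v|\leq1$, so the Abel--Jacobi map moves a distance $O(1)$ there. In an Appell--Humbert frame, the logarithm of a canonical metric is a Hermitian form in this displacement. Hence $mL$ has a frame whose logarithmic norm varies by $O(m(B+(a+b)/n))$. In both cases, Cauchy's inequalities bound the Taylor coefficients.

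All the points $(\gamma x,\gamma y)$ have the same $L$-height, because $T$ commutes with $G$. Combine the product formula for the determinant with \eqref{small}. The terms $cm\rho$ cancel. Letting $m\to\infty$ and then $\beta\to0$, we get
\begin{equation}\label{key}
\tfrac16L_0^3\leq nt_1t_2\Big(-\langle Tx,y\rangle+O\big((\tfrac an+t_1)w(x)+(\tfrac bn+t_2)w(y)+B\big)\Big).
\end{equation}
Running the same argument with evaluations on $\Sigma$ alone gives $L_0^3\leq0$.

It remains to bound $L_0^3$ from below. The bundles $F_i$ are invariant under $G\times1$, and $\sum_\gamma\PP_{T\gamma}=0$. Hence $F_i\cdot F_k\cdot\PP_T=0$. Triple products of the $F_i$ vanish since $F^2=0$. By $\S2.2$(ii) and Lemma \ref{MassLem},
\[
L_0^3=9(aF_1+bF_2)\cdot\PP_T^2-\PP_T^3=-\PP_T^3+O\big(B^2(a+b)\log p\big).
\]
By Lemma \ref{CurveLem}, the inequality $L_0^3\leq0$ applies to both $T$ and $-T$ when $a=b=2Bg$. This gives $|\PP_T^3|\ll B^3g\log p$. So for the given $a$ and $b$ we have $-L_0^3\ll_B(a+b+n)\log p$, and the result follows from \eqref{key}.
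\end{proof}

\subsection{Proof of Theorem \ref{GapThm}}
Say $x\in X_1$, $y\in X_2$, and $w(x)\leq w(y)$. Put $W=\sqrt{w(x)w(y)}$, so that $W\geq\sqrt C\log p$. For suitable signs, the sum in the theorem is $\langle Tx,y\rangle$, where $T$ is the component $J_1\to J_2$ of $\sum_f\pm e_f$. By continuity, it suffices to show $\langle Tx,y\rangle\leq\varepsilon W$ for every rational $T$ which commutes with $G$ and has $\|T\|\leq1$.

Fix a small rational $\kappa>0$, and choose a rational $R\geq1$ within a factor 2 of $\sqrt{w(y)/w(x)}$. Put
\[
t_1=\kappa R,\qquad t_2=\kappa/R,\qquad a=\min\{\kappa Rn,\ n+R/\kappa\},\qquad b=\kappa n/R.
\]
Note that $R\log p\ll W$. Suppose $T_0$ is rational and commutes with $G$, that $\|T_0\|\ll_\kappa1$, and that $aF_1+bF_2-\PP_{T_0}$ is geometrically nef. Then Proposition \ref{DetProp} gives
\begin{equation}\label{nefcase}
\langle T_0x,y\rangle\leq O(\kappa W)+O_\kappa(\log p+W/n).
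\end{equation}
This is at most $\varepsilon W/2$ if we choose $\kappa$ small and then $C$ large. We consider two cases.

First suppose $a=n+R/\kappa$. Then $a\geq2g+g/b$, so
\[
aM_1+bM_2\geq2gM_1+2\sqrt{gM_1M_2}.
\]
By Lemma \ref{CurveLem} we may take $T_0=T$, and we are done.

Next suppose $a=\kappa Rn$. For large $p$ this forces $R\leq2/\kappa$. Suppose $(T,T)\leq g$ and $aF_1+bF_2-\PP_T$ is not geometrically nef. As this class is $G$-invariant, it is negative on the reduced union $Z$ of the $G$-translates of an irreducible curve, which is not a fiber. By Lemma \ref{CurveLem},
\begin{equation}\label{neg}
2\kappa n\sqrt{M_1M_2}\leq aM_1+bM_2<2(T,S_Z)\leq2\sqrt{gM_1M_2}+2g\sqrt{\min\{M_1,M_2\}}.
\end{equation}
For large $p$, this gives $M_1,M_2\leq Y:=\kappa^{-2}$. Since $G$ has no proper subgroup of index less than $p$, the curve $Z$ is irreducible.

The quotient $Z/G$ carries functions $j_1,j_2$ of degree at most $Y$. Elliptic curves with these $j$-invariants have projectively isomorphic $p$-torsion. Comparing determinants shows that their $p$-torsion is isomorphic after a quadratic twist. By Theorem \ref{BTthm}, they are then isogenous. So $Z$ lies over a modular curve $X_0(N)$ in the $(j_1,j_2)$-plane, with $N\leq Y$.

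In particular, $Z$ takes cusps to cusps, and $S_Zx$ is a sum of at most $Y$ points $x'$ which are $N$-isogenous to $x$. These satisfy $w(x')\ll_\kappa w(x)$, and $x'\neq y$ by hypothesis. Since $R\leq2/\kappa$, Corollary \ref{MumfordCor} gives
\begin{equation}\label{hecke}
\langle S_Zx,y\rangle\leq O_\kappa\big(W/p+\sqrt{W\log p}\big).
\end{equation}

Now replace $T$ by $T-\kappa Y^{-2}S_Z$, which still commutes with $G$. We have $(T,S_Z)>\kappa g$ by \eqref{neg}, and $(S_Z,S_Z)\leq Y^2g$. So this step lowers $(T,T)$ by at least $\kappa^2Y^{-2}g$. After at most $Y^2\kappa^{-2}$ such steps we reach a $T_0$ to which \eqref{nefcase} applies. By \eqref{hecke}, the terms we removed contribute at most $\varepsilon W/2$ when $C$ is large. \qed

\section{Congruent Elliptic Curves}

We now combine Sections 3 and 4. The first result is uniform in the points and does not refer to their field of definition.

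\begin{thm}\label{IndepThm}
For each $r\geq1$ and $\delta>0$ there is a constant $C$ with the following property. Let $p>C$, and let $x_1,\dots,x_r\in\XX(\overline\Q)$ be pairwise non-isogenous non-CM points. Suppose $h(x_i)\geq C\log p$ for $i\geq2$, and that either $h(x_1)\geq C\log p$ or $h(x_1)\leq\frac1{100}\log p$. Then $(x_1)_f,\dots,(x_r)_f$ are linearly independent for at least $(1-\delta)\#\NN_p$ of the forms $f\in\NN_p$.
\end{thm}

\begin{proof}
We have $\sum_{f\neq f'}\theta_{e^f}\cdot F\leq2\,\theta\cdot F$. So by Lemma \ref{MassLem} there is a constant $C_1=C_1(\delta)$ such that all but $\frac\delta2\#\NN_p$ forms satisfy
\[
f\neq f'\qquad\text{and}\qquad3\log p\leq u(e^f)\leq C_1\log p.
\]
Call these forms good. For good $f$ and $s=\dim\pi_f$, Proposition \ref{FlatProp} gives $\frac n{2s}|e^fx_i|^2\geq w(x_i)/3$. This is clear if $h(x_i)\geq C\log p$ with $C$ large. If $h(x_i)\leq\frac1{100}\log p$, it holds because $3-\sqrt{6.3}>0.48$. By \eqref{half}, we conclude that
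\[
|(x_i)_f|^2\gg w(x_i)/p^2.
\]

Let $c_f(i,k)$ be the cosine of the angle between $(x_i)_f$ and $(x_k)_f$. For $i\neq k$, Theorem \ref{GapThm} now gives $\sum_{f\text{ good}}|c_f(i,k)|\ll\varepsilon p^2$. So only $O(r^3\varepsilon p^2)$ good forms have $|c_f(i,k)|\geq1/r$ for some $i\neq k$. For the other good forms, the matrix $(c_f(i,k))$ is strictly diagonally dominant, hence invertible. Take $\varepsilon$ small in terms of $r$ and $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Let $E=E_1,E_2,\dots,E_r$ be $p$-congruent and pairwise non-isogenous over $K$. By Serre's Open Image Theorem \cite{Ser}, we may assume their common mod $p$ representation is surjective. Then no $E_i$ has CM. Moreover, no two are isogenous over $\overline K$. Otherwise one would be $K$-isogenous to a nontrivial quadratic twist of the other, and $E[p]$ would be isomorphic to its own twist by a nontrivial quadratic character, contrary to surjectivity.

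Let $x_i\in X_E(p)(K)$ be the corresponding points. The height $h(x_1)$ is independent of $p$, while $h(x_i)\gg_{E,K}p^{1/\gamma}$ for $i\geq2$ by Theorem \ref{MWthm}. So Theorem \ref{IndepThm} applies for large $p$. Since the Hecke operators are defined over $K$, each $(x_i)_f$ lies in the $f$-eigenspace of $J_E(p)(K)\otimes\R$. Hence $r_f\geq r$ whenever these $r$ vectors are independent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{FreyCor}]
Apply Theorem \ref{MainThm} with $r+1$ and $\delta/2$ in place of $r$ and $\delta$.
\end{proof}

\end{document}
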